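\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oH}{\overline{H}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\klt}{\mathrm{klt}}
\newcommand{\sst}{\mathrm{ss}}
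\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[K-moduli and the Hassett--Keel--Looijenga program]{K-moduli and the Hassett--Keel--Looijenga program in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider pairs $(X,D)$, where $X$ is a Fano manifold of any dimension and $D\sim_{\bQ}-rK_X$ with $r$ large. We prove that their K-moduli spaces are the models $\Proj R(\sF,\lambda+\beta\Delta)$ of the moduli space $\sF$ of klt Calabi--Yau pairs, and that the last of them is a small modification of the Baily--Borel compactification. Thus the structure found by Laza--O'Grady and Ascher--DeVleming--Liu for quartic K3 surfaces is a general one. The main ingredient is an effective birationality theorem for klt Fano varieties with fixed Hilbert function, with no bound on their singularities. We also prove a version for Calabi--Yau hypersurfaces, including quintic threefolds.
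\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\sF$ be a locally symmetric variety of type IV with Hodge line bundle $\lambda$. Its Baily--Borel compactification is $\sF^*=\Proj R(\sF,\lambda)$. Looijenga \cite{Loo03} discovered that GIT compactifications of $\sF$ often have the form $\Proj R(\sF,\lambda+\Delta)$, so that classical invariants are automorphic forms with poles along a divisor $\Delta$. Laza and O'Grady \cite{LO16} proposed to join the two spaces by the models $\Proj R(\sF,\lambda+\beta\Delta)$. This \emph{Hassett--Keel--Looijenga program} makes three structural predictions: the rings are finitely generated, the model for small $\beta$ is the $\bQ$-Cartierization of $\Delta$ on $\sF^*$, and the models have a geometric meaning.

For hyperelliptic quartic K3 surfaces the program was carried out in \cite{LO21}. Ascher, DeVleming and Liu \cite{ADL20} then identified every model with a K-moduli space of $(4,4)$ curves on $\bP^1\times\bP^1$, and used this to treat all quartic K3 surfaces \cite{ADL21}. Similar results are known for some other locally symmetric varieties, see for instance \cite{HM26,ADLLZ26}.

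Both sides of this identification make sense far beyond K3 surfaces. K-moduli spaces and their wall crossings exist in every dimension \cite{ADL19}, and so do Baily--Borel compactifications \cite{BFMT25}. What could separate them is a divisor in a K-moduli space whose general point is not a klt Calabi--Yau pair, since a form on $\sF$ may have a pole along such a divisor. In the known examples these divisors are excluded by classifying the degenerations that occur. In this paper we exclude them without a classification, for all Fano manifolds, once the degree of the boundary is large.

Fix a deformation family of pairs $(X,D)$, where $X$ is a Fano manifold of dimension $n$ and $D\sim_{\bQ}-rK_X$ is a smooth divisor with $r>1$ rational. For $c\in(0,1)$, let $\oK_c$ be the normalization of the K-moduli space of the pairs $(X,\frac crD)$ and their limits. Let $c_0$ be the infimum of those $c$ for which $\oK_c\neq\emptyset$. We have $c_0<1$, and $c_0=0$ if the general $X$ is K-semistable. Let $\sF$ be the normalized moduli space of those $\bQ$-Gorenstein limits $(X,D)$ for which $X$ is Fano and the Calabi--Yau pair $(X,\frac1rD)$ is klt. It carries the Hodge line bundle $\lambda$ of these pairs. We take $\Delta$ to be the CM line bundle of the underlying varieties $X$, divided by $(n+1)(-K_X)^n$. Finally, put $\kappa_n=(\frac{n}{n+1})^n>\frac1e$.

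\begin{thm}\label{mthm:HKL}
There is a number $r_0$, depending only on $n$, such that the following hold for every family with $r\geq r_0$.
\begin{enumerate}
\item For $c\in(c_0,1)$ and $\beta=\frac{1-c}{c}$, the ring $R(\sF,\lambda+\beta\Delta)$ is finitely generated, and
\[
\oK_c\cong\Proj R(\sF,\lambda+\beta\Delta).
\]
The CM line bundle corresponds to a positive multiple of $\lambda+\beta\Delta$.
\item The ring $R(\sF,\lambda)$ is finitely generated, and $\sF$ is an open subset of $\sF^*:=\Proj R(\sF,\lambda)$. For $0<\epsilon\ll1$ there is a small morphism $\oK_{1-\epsilon}\to\sF^*$, which is an isomorphism over $\sF$ and is the $\bQ$-Cartierization of $\Delta$.
\item For $c_0<c'<c<1$, the map $\oK_c\dashrightarrow\oK_{c'}$ is a birational contraction.
\end{enumerate}
Moreover, given $\kappa<\kappa_n$, the complements of $\sF$ in $\oK_{1-\epsilon}$ and in $\sF^*$ have codimension at least $\kappa\dim\sF$ once $r$ is large in terms of $n$ and $\kappa$.
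\end{thm}

In other words, lowering $c$ runs the $\Delta$-minimal model program with scaling of $\lambda$. Part (3) was posed as a question for plane curves of degree $d$ in \cite[Section 9]{ADL19}, and proved there when $3\mid d$ or $d<13$. For hypersurfaces, and for the curves studied in \cite{ADL20}, the theorem takes Looijenga's form.

\begin{cor}\label{mcor:GIT}
Consider hypersurfaces of degree $d$ in $\bP^n$, or $(d,d)$ curves on $\bP^1\times\bP^1$, with $d$ sufficiently large. Then $\Delta$ is represented by an effective $\bQ$-divisor on $\sF$ contained in the locus where the ambient variety degenerates. The rings $R(\sF,\lambda+\beta\Delta)$ of forms with poles along $\Delta$ are finitely generated for all $\beta\geq0$. Their $\Proj$ is $\sF^*$ for $\beta=0$, a K-moduli space for $\beta>0$, and the GIT quotient for $\beta\gg0$.
\end{cor}

The difficulty is that the varieties $X$ appearing in $\oK_c$ form larger and larger families as $r$ grows. Already $\bP^2$ has infinitely many klt degenerations, and their log discrepancies tend to zero. So one cannot choose $r$ large with respect to $X$. We overcome this with the following result.

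\begin{thm}\label{mthm:bir}
Fix $n$ and a function $h$. There is an integer $m_0$ with the following property. If $X$ is a klt Fano variety of dimension $n$ with $h^0(X,-mK_X)=h(m)$ for all $m\geq0$, then $|-mK_X|$ defines a birational map for every $m\geq m_0$.

In particular, for $\bQ$-Gorenstein smoothable klt Fano varieties one can take $m_0$ depending only on $n$, and these varieties are birationally bounded.
\end{thm}

Birkar \cite[Theorem 1.2]{Bir19} proved effective birationality for $\epsilon$-lc Fano varieties. It fails for klt Fano varieties in general, even when the volume is bounded below \cite[Section 6]{HL20}. Our proof rests on Birkar's boundedness of complements.

Theorem \ref{mthm:HKL} does not cover $r=1$, where $D$ is itself a Calabi--Yau variety. Here we obtain a version of the program by changing the class $\Delta$. The resulting stability condition is a case of the K-stability of linear systems of Abban and Hattori \cite{AH26}.

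\begin{thm}\label{mthm:CY}
Let $n\geq3$. There are normal projective good moduli spaces $\oH_c$, $c\in(0,1)$, of pairs $(X,D)$ with $X$ a klt Fano degeneration of $\bP^n$ and $D\in|-K_X|$. They change at finitely many walls and have the following properties.
\begin{enumerate}
\item For $c\ll1$, $\oH_c$ is the GIT quotient of hypersurfaces of degree $n+1$ in $\bP^n$.
\item The pairs in $\oH_{1-\epsilon}$ are log canonical. The Hodge line bundle $\lambda$ is semiample on $\oH_{1-\epsilon}$, and its ample model is the Baily--Borel compactification.
\item For the class $\Delta'$ in \eqref{eq:deltaprime} and $\beta=\frac{1-c}{c}$, we have $\oH_c\cong\Proj R(\oH_{1-\epsilon},\lambda+\beta\Delta')$. This ring is finitely generated, and $\oH_{1-\epsilon}\dashrightarrow\oH_c$ is a birational contraction.
\end{enumerate}
\end{thm}

We do not compute the walls or the number $r_0$, and we do not know whether the morphism in Theorem \ref{mthm:CY}(2) is small.

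\subsection*{Organization}
Section \ref{sec:prelim} collects what we need about K-moduli spaces and their line bundles. In Section \ref{sec:degen} we prove Theorem \ref{mthm:bir}. We deduce a bound, uniform over all degenerations, for the number of sections whose order along a valuation is close to or above the average. In Section \ref{sec:nonklt} we show that the tangent spaces to the locus of K-semistable non-klt pairs consist of such sections, so that this locus has large codimension. Theorem \ref{mthm:HKL} and Corollary \ref{mcor:GIT} are proved in Section \ref{sec:main}, and Theorem \ref{mthm:CY} in Section \ref{sec:CY}.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$. The parameters $c$ and $\beta$ are always rational. A \emph{$\bQ$-Fano variety} is a klt projective variety $X$ with $-K_X$ ample.

\subsection{K-stability}
Let $X$ be a $\bQ$-Fano variety of dimension $n$, and let $E$ be a prime divisor over $X$ with log discrepancy $A_X(E)$. For an ample $\bQ$-divisor $L$ put
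\[
S_L(E)=\frac{1}{L^n}\int_0^\infty\vol(L-tE)\,dt,\qquad S(E)=S_{-K_X}(E).
\]
If $s$ is a section of a $\bQ$-Cartier Weil divisor, then $\ord_E s$ is the coefficient of $E$ in the pull-back of the divisor of $s$.

Let $\Theta\sim_{\bQ}-xK_X$ be effective, with $0\leq x<1$. By \cite{Fuj19,Li17}, the pair $(X,\Theta)$ is K-semistable if and only if
\begin{equation}\label{eq:val}
A_X(E)-\ord_E\Theta-(1-x)S(E)\geq0\qquad\text{for all }E.
\end{equation}
It is K-stable if the left side is at least $\gamma S(E)$ for some $\gamma>0$ independent of $E$.

For $D\sim_{\bQ}-rK_X$, we call $(X,D)$ \emph{$c$-K-(semi)stable} if $(X,\frac crD)$ is K-(semi)stable. The following interpolation lemma is standard (cf.\ \cite[Proposition 2.13]{ADL19}).

\begin{lem}\label{lem:interp}
If $(X,D)$ is $c$-K-semistable for all $c$ close to $1$, then $(X,\frac1rD)$ is lc. Suppose that $(X,\frac1rD)$ is klt. Then $(X,D)$ is $c$-K-stable for $c$ close to $1$, and if it is $c'$-K-semistable, then it is $c$-K-stable for all $c\in(c',1)$.
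\end{lem}

\begin{proof}
The left side of \eqref{eq:val} is an affine function of $c$. At $c=0$ it is at least $-S(E)$. At $c=1$ it is the log discrepancy of $(X,\frac1rD)$. In the klt case this is at least a fixed positive multiple of $A_X(E)$, hence of $S(E)$ by \cite{BJ20}.
\end{proof}

\subsection{CM and Hodge line bundles}
Let $f:(\cX,\Theta)\to T$ be a flat projective family of normal $n$-dimensional pairs over a normal variety, with $-(K_{\cX/T}+\Theta)$ $\bQ$-Cartier and $f$-ample. We call this a \emph{log Fano family}. Its CM $\bQ$-line bundle is the Deligne pairing
\[
\lambda_{\CM}=-\big\langle(-K_{\cX/T}-\Theta)^{n+1}\big\rangle .
\]
Equivalently, the Knudsen--Mumford expansion of $\det f_*\cO(-m(K_{\cX/T}+\Theta))$ has leading term $-\frac{m^{n+1}}{(n+1)!}\lambda_{\CM}$; see \cite[Section 3]{CP21}.

Suppose that the fibers $X$ are $\bQ$-Fano, that $K_{\cX/T}$ is $\bQ$-Cartier, and that $\Theta=\sum\frac{x_i}{r}\cD_i$, where $K_{\cX/T}+\frac1r\cD_i\sim_{\bQ}f^*\lambda_i$. Then $\lambda_i$ is the \emph{Hodge line bundle} of $(\cX,\frac1r\cD_i)$. Put
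\[
\Delta=-\frac{\langle(-K_{\cX/T})^{n+1}\rangle}{(n+1)(-K_X)^n},\qquad x=\sum x_i.
\]
Multilinearity gives
\begin{equation}\label{eq:CM}
\lambda_{\CM}=(n+1)(1-x)^n(-K_X)^n\Big(\sum x_i\lambda_i+(1-x)\Delta\Big).
\end{equation}

The letter $G$ always denotes a projective linear group. A $\bQ$-line bundle $\Lambda$ on a normal $G$-variety $Z$ has a unique linearization. We write $R(Z,\Lambda)=\bigoplus_kH^0(Z,k\Lambda)^G$, where $k$ runs over the multiples of a sufficiently divisible integer.

\subsection{K-moduli spaces}\label{sec:Kmoduli}

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{ADL19}, \cite{XZ20,LXZ22}}]\label{thm:Kmoduli}
Fix $n$ and $r>1$. For $c\in(0,1)$, the $\bQ$-Gorenstein smoothable $c$-K-semistable pairs $(X,D)$ form an Artin stack of finite type. It has a projective good moduli space, to which $\lambda_{\CM}$ descends as an ample $\bQ$-line bundle. The stack is locally constant in $c$ outside finitely many rational walls.
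\end{thm}

Since there are finitely many walls, all the varieties $X$ that occur are embedded by $|-\ell K_X|$ for a single $\ell$. By \cite[Section 3]{ADL19}, the embedded smoothable pairs that are $c$-K-semistable for some $c$ form a locally closed subset of a Hilbert scheme of pairs, in which the smooth pairs are dense. A \emph{deformation family} is an irreducible component of this set. Let $Z$ be its normalization, with its action of $G$.

Let $Z_c\subset Z$ be the open locus of $c$-K-semistable pairs. It has a normal projective good quotient $Z_c\to\oK_c$. By \eqref{eq:CM}, the class $\lambda+\frac{1-c}{c}\Delta$ descends to an ample class on $\oK_c$. Taking two values of $c$ in the last chamber shows that $\lambda$ and $\Delta$ both descend to $\oK_{1-\epsilon}$.

Let $Z^{\klt}\subset Z$ be the dense open locus where $(X,\frac1rD)$ is klt. A K-stable pair has a closed orbit and a finite stabilizer, so its orbit is a whole fiber of the quotient map. By Lemma \ref{lem:interp}, $Z^{\klt}$ is therefore the preimage of an open subset $\sF\subset\oK_{1-\epsilon}$, and
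\[
R(\sF,\lambda+\beta\Delta)=R(Z^{\klt},\lambda+\beta\Delta).
\]
The same lemma shows that the general pair is $c$-K-stable for $c>c_0$. So for $c>c_0$ the function field of $\oK_c$ is $\bC(Z)^G$.

\subsection{Sections of the CM and Hodge line bundles}
The next lemma is a form of the known fact that K-semistable fillings minimize the CM degree; see \cite{Hat22} and the references there. We include a proof, which uses the compatible bases of \cite{BX19}.

\begin{lem}\label{lem:min}
Let $(\cX,\Theta)$ and $(\cX',\Theta')$ be log Fano families over a smooth pointed curve $0\in B$, identified over $B\setminus\{0\}$. Suppose that $(\cX_0,\Theta_0)$ is K-semistable. Then a rational section of $k\lambda_{\CM}$ that is regular at $0$ is also regular at $0$ as a section of $k\lambda'_{\CM}$.
\end{lem}

\begin{proof}
Let $t$ be a uniformizer at $0$, and let $m$ be sufficiently divisible. The sections of $-m(K_{\cX/B}+\Theta)$ and of $-m(K_{\cX'/B}+\Theta')$ form two $\cO_{B,0}$-lattices in one vector space, of dimension $N_m$ say. Choose a basis $s_i$ of the first such that the $t^{-a_i}s_i$ form a basis of the second. Let $\Gamma=\frac1{mN_m}\sum\dv(s_i)$ on $\cX$.

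Put $w=\ord_{\cX_0'}$ and $A=A_{\cX,\Theta+\cX_0}(w)\geq0$. Comparing the two log canonical divisors along $\cX_0'$ gives $w(\dv s_i)=a_i+mA$. The restriction $\Gamma|_{\cX_0}$ is a divisor of $m$-basis type. Let $\delta_m$ be the infimum of the log canonical thresholds of such divisors with respect to $(\cX_0,\Theta_0)$. Inversion of adjunction gives
\[
\delta_m\Big(A+\frac{\sum a_i}{mN_m}\Big)=\delta_m\,w(\Gamma)\leq A .
\]
By K-semistability $\lim\delta_m\geq1$ \cite{BJ20}. Hence $b:=\lim(n+1)!\,m^{-n-1}\sum a_i\leq0$. The determinant of the second lattice is $t^{-\sum a_i}$ times that of the first. So the lattice of $k\lambda'_{\CM}$ is $t^{kb}$ times that of $k\lambda_{\CM}$, and contains it.
\end{proof}

We will use semistable reduction in the following form. If $Z$ has a projective good quotient, then a point of $Z$ over the fraction field of a discrete valuation ring extends over the ring, after a finite extension and a translation by $G$.

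\begin{prop}\label{prop:extend}
Let $Z$ be a normal $G$-variety carrying an equivariant log Fano family. Suppose that the K-semistable locus $Z^{\sst}$ is nonempty and has a projective good quotient. Then $R(Z,\lambda_{\CM})=R(Z^{\sst},\lambda_{\CM})$.
\end{prop}

\begin{proof}
Suppose that an invariant section $\sigma$ on $Z^{\sst}$ has a pole along a divisor of $Z$. Choose a curve $B\to Z$ with $B\setminus\{0\}\to Z^{\sst}$, on which $\sigma$ has a pole at $0$. After a finite base change, the family over $B\setminus\{0\}$ has a second filling coming from $Z^{\sst}$. The section $\sigma$ is regular for this filling, which contradicts Lemma \ref{lem:min}.
\end{proof}

For the Hodge line bundle we use the b-semiampleness theorem \cite[Theorem 1.5]{BFMT25}: the moduli b-divisor of an lc-trivial fibration whose boundary is effective over the generic point is b-semiample.

\begin{prop}\label{prop:semiample}
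Let $Z$ be a normal $G$-variety carrying an equivariant $\bQ$-Gorenstein family of lc Calabi--Yau pairs. Suppose that $Z$ has a projective good quotient $\oK$ to which $\lambda$ descends. Then $\lambda$ is semiample on $\oK$.
\end{prop}

\begin{proof}
A multisection of $Z\to\oK$ gives a normal projective variety $T$, a generically finite surjection $\mu:T\to\oK$, and a family over an open subset of $T$. Extend it to an lc-trivial fibration over $T$, allowing negative vertical coefficients.

Let $P$ be a prime divisor over $T$. After a finite extension of its valuation ring, the generic fiber has a filling coming from $Z$. The special fiber is lc, so by inversion of adjunction the discriminant vanishes there and the moduli part is $\lambda$. The moduli b-divisor commutes with generically finite base change \cite{Amb05}. Hence it is the b-Cartier divisor defined by $\mu^*\lambda$. Thus $\mu^*\lambda$ is semiample, and so is $\lambda$ because $\oK$ is normal.
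\end{proof}

\section{Degenerations of Fano manifolds}\label{sec:degen}

\subsection{Hilbert functions}
To allow rational $r$, we work with a root of $-K_X$.

\begin{defn}
Fix positive integers $n,\iota$ and a function $h$. Let $\cS=\cS(n,\iota,h)$ be the set of pairs $(X,L)$, where $X$ is a $\bQ$-Fano variety of dimension $n$ and $L$ is a Weil divisor with
\[
\iota L\sim-K_X,\qquad h^0(X,mL)=h(m)\quad\text{for all }m\geq0 .
\]
A constant is \emph{uniform} if it depends only on $(n,\iota,h)$.
\end{defn}

We assume $\cS\neq\emptyset$. Then $h(m)=(1+o(1))Vm^n/n!$, where $V=L^n>0$ is uniform.

\begin{lem}\label{lem:smoothable}
Let $\cX\to B$ be a $\bQ$-Gorenstein smoothing of a $\bQ$-Fano variety $X=\cX_0$. Write the anticanonical class of a general fiber as $\iota H$ with $H$ primitive, and put $h(m)=h^0(mH)$. Then there is a divisor $L$ with $(X,L)\in\cS(n,\iota,h)$. If $\cD\sim_{\bQ,B}-rK_{\cX/B}$ is a Weil divisor containing no fiber, then $d=r\iota$ is an integer and $\cD_0\sim dL$. For fixed $n$, only finitely many $(\iota,h)$ arise.
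\end{lem}

\begin{proof}
After a finite base change and shrinking $B$, the class $H$ is given by a divisor over $B\setminus\{0\}$. Let $\cL$ be its closure and $L=\cL|_X$. The Picard group of a Fano manifold is torsion free, and all fibers are reduced and irreducible. So $d$ is an integer, and after shrinking again $\iota\cL\sim-K_{\cX}$ and $\cD\sim d\cL$.

The total space is klt by inversion of adjunction. Hence $\cO_{\cX}(m\cL)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98} and restricts to $\cO_X(mL)$. For $m\geq0$ the higher cohomology vanishes on every fiber by Kawamata--Viehweg vanishing, so $h^0(X,mL)=h(m)$. The last claim follows from the boundedness of Fano manifolds \cite{KMM92}.
\end{proof}

\subsection{Effective birationality}
By \cite[Theorem 1.1]{Bir19}, there is an integer $N=N(n)$ such that every $\bQ$-Fano variety of dimension $n$ has a boundary $B$ with $(X,B)$ lc and $NB\in|-NK_X|$.

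Let $\phi_m$ be the rational map defined by $|mL|$. On a suitable log resolution $\pi:Y\to X$, the pull-backs of the members of $|mL|$ are the divisors $M+\Phi_m$. Here $\Phi_m$ is a fixed effective $\bQ$-divisor, and $M$ runs through a base point free linear system $|M_m|$.

\begin{lem}\label{lem:mult}
Let $H$ be a big and base point free divisor on a normal projective variety $T$ of dimension $k$, and let $t\in T$ be a general point. Then $\mult_tP\leq P\cdot H^{k-1}$ for every effective divisor $P$.
\end{lem}

\begin{proof}
The members of $|H|$ through $t$ have finite base locus. So $k-1$ general such members meet $P$ properly, and $t$ contributes at least $\mult_tP$ to the intersection.
\end{proof}

The key point is that $h$ grows at most like $m^k$ as long as $\phi_m$ has a $k$-dimensional image.

\begin{prop}\label{prop:key}
Let $(X,L)\in\cS$. Let $a$ be a multiple of $\iota N$ and $m$ a multiple of $a$. Suppose that the images of $\phi_a$ and $\phi_m$ have the same dimension $k\geq1$. Then
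\[
h(m)\leq\binom{Cm+k}{k},\qquad\text{where }C=2h((k-1)a)+2 .
\]
\end{prop}

\begin{proof}
Let $\pi:Y\to X$ be a log resolution of both linear systems. Let $g:Y\to T$ be the Stein factorization of $(\phi_a,\phi_m)$. Since $\phi_a$ factors rationally through $\phi_m$, we have $\dim T=k$. Moreover $M_a=g^*H$ and $M_m=g^*P$ for big and base point free divisors $H$ and $P$.

Put $e=P\cdot H^{k-1}$. By Lemma \ref{lem:mult}, a section of $P$ is determined by its $e$-jet at a general point. So $h(m)\leq\binom{e+k}{k}$, and it remains to show that $e\leq Cm$.

Write $K_Y+\Gamma=\pi^*K_X$. The divisor $\Gamma$ is exceptional with coefficients less than $1$. Since $\frac m\iota B\in|mL|$, we have $\frac\iota m\Phi_m\leq\pi^*B$. As $(X,B)$ is lc, the coefficients of $\Gamma+\frac\iota m\Phi_m$ are at most $1$. Hence
\[
\Theta:=\Gamma+\tfrac{\iota}{2m}\Phi_m
\]
has coefficients less than $1$, and $\lceil-\Theta\rceil$ is effective and exceptional. Consider the integral divisor
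\[
J=\lceil-\Theta\rceil+(k-1)M_a .
\]
Pushing forward to $X$ gives $h^0(Y,J)\leq h((k-1)a)$.

For $0\leq i\leq k-1$, let $Y_i$ be the intersection of $i$ general members of $|M_a|$, chosen so that $Y_{i+1}\subset Y_i$. It is smooth and irreducible, the fractional part $\{\Theta\}$ restricts to a simple normal crossing divisor on it, and $\pi^*L|_{Y_i}$ is nef and big. By adjunction,
\begin{equation}\label{eq:adj}
J|_{Y_i}-K_{Y_i}-\{\Theta\}|_{Y_i}\sim_{\bQ}\Big(\tfrac\iota2\pi^*L+\tfrac{\iota}{2m}M_m+(k-1-i)M_a\Big)\Big|_{Y_i}.
\end{equation}
For $i\leq k-2$, Kawamata--Viehweg vanishing gives $H^1(Y_i,J-M_a)=0$. Thus $H^0(Y,J)$ surjects onto $H^0(Y_{k-1},J)$.

The variety $Y_{k-1}$ is fibered over a smooth curve in $T$, on which $P$ has degree $e$. Let $j=\lfloor\frac{\iota e}{2m}\rfloor$, and let $G_1,\dots,G_j$ be distinct general fibers. Then $\frac{\iota}{2m}M_m-\sum G_l$ is nef on $Y_{k-1}$. So \eqref{eq:adj} gives $H^1(Y_{k-1},J-\sum G_l)=0$, and
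\[
H^0(Y_{k-1},J)\longrightarrow\bigoplus_{l=1}^jH^0(G_l,J)
\]
is surjective. Each summand is nonzero, because $J|_{G_l}\sim\lceil-\Theta\rceil|_{G_l}$ is effective. Therefore $j\leq h((k-1)a)$, which gives $e\leq Cm$.
\end{proof}

\begin{thm}\label{thm:bir}
There is a uniform integer $a$ such that for every $(X,L)\in\cS$, the map $\phi_a$ is generically finite and $\phi_m$ is birational for all $m\geq(n+1)a$.
\end{thm}

\begin{proof}
We construct uniform multiples $a_1,\dots,a_n$ of $\iota N$ such that the image of $\phi_{a_k}$ has dimension at least $k$ for all $(X,L)\in\cS$. Choose $a_1$ with $h(a_1)\geq2$. Given $a_k$ with $k<n$, put $C=2h((k-1)a_k)+2$. Since $h$ grows like $m^n$, there is a multiple $a_{k+1}$ of $a_k$ with $h(a_{k+1})>\binom{Ca_{k+1}+k}{k}$. By Proposition \ref{prop:key}, the image of $\phi_{a_{k+1}}$ cannot have dimension $k$. We take $a=a_n$.

The passage to birationality is standard. Let $\phi:Y\to\bP^{h(a)-1}$ be the morphism given by $|M_a|$. For $m\geq(n+1)a$ put
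\[
J=K_Y+\lceil(m+\iota-(n+1)a)\pi^*L\rceil .
\]
By vanishing, $R^i\phi_*\cO_Y(J)=0$ and $H^i(Y,J+lM_a)=0$ for $i>0$ and $l\geq0$. So $\phi_*\cO_Y(J+nM_a)$ is $0$-regular, hence globally generated. Thus $|J+nM_a|$ separates the points of a general fiber of $\phi$, and $|J+(n+1)M_a|$ is birational. Its sections push forward to sections of $mL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:bir}]
Apply Theorem \ref{thm:bir} with $\iota=1$. By Lemma \ref{lem:smoothable}, smoothable varieties of dimension $n$ have only finitely many anticanonical Hilbert functions. The image of $|-m_0K_X|$ has degree at most $m_0^n(-K_X)^n$, which gives birational boundedness.
\end{proof}

\subsection{Counting sections}
On a fixed variety the next estimate is a routine consequence of the theory of Okounkov bodies. What matters here is that the constant does not depend on $X$.

\begin{prop}\label{prop:count}
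There is a uniform constant $C$ such that for all $(X,L)\in\cS$, all prime divisors $E$ over $X$, all $m\geq1$ and all $\theta\in[0,1]$,
\[
\dim\{s\in H^0(X,mL)\mid\ord_Es\geq m\theta S_L(E)\}\leq(1-\theta^n\kappa_n)\frac{Vm^n}{n!}+Cm^{n-1}.
\]
\end{prop}

\begin{proof}
Put $t=\theta S_L(E)$. Let $a$ be as in Theorem \ref{thm:bir}, and choose $\pi:Y\to X$ resolving $|aL|$ and containing $E$ as a smooth divisor. The class $\pi^*L-tE$ is big.

Let $\Omega$ be its Okounkov body with respect to an infinitesimal flag at a general point $y\in Y$ \cite[Section 5]{LM09}. The first coordinate of the valuation vector of a divisor is its multiplicity at $y$, and the other coordinates are at most the first. Since $M_a$ is big and base point free, Lemma \ref{lem:mult} bounds these multiplicities by
\[
\pi^*L\cdot M_a^{n-1}\leq a^{n-1}V .
\]
So $\Omega$ lies in the uniform cube $[0,a^{n-1}V]^n$.

The dimension to be estimated equals the number of valuation vectors of the nonzero sections in question, and these are lattice points of $m\Omega$. Their number is at most the volume of $m\Omega+[0,1]^n$. By monotonicity of mixed volumes, this is at most
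\[
\vol(L-tE)\frac{m^n}{n!}+Cm^{n-1}
\]
with $C$ uniform.

It remains to show that $\vol(L-tE)\leq(1-\theta^n\kappa_n)V$. Let $\Omega'$ be the Okounkov body of $\pi^*L$ for a flag beginning with $E$. For $u\geq0$, the part $\Omega'\cap\{x_1\geq u\}$ has volume $\vol(L-uE)/n!$. Hence the barycenter of $\Omega'$ has first coordinate $S_L(E)$. By Gr\"unbaum's inequality \cite{Gru60}, the part $\{x_1\leq S_L(E)\}$ has at least $\kappa_n$ times the volume of $\Omega'$. Since $L$ is ample, $\Omega'$ contains a point with $x_1=0$. The homothety of ratio $\theta$ centered there maps this part into $\Omega'\cap\{x_1\leq t\}$, which proves the claim.
\end{proof}

\section{The non-klt locus in K-moduli}\label{sec:nonklt}

\subsection{Families of non-klt divisors}
As a non-klt divisor moves, the valuation responsible for its singularity moves with it. We control this by differentiating in the parameter direction, as Ein, K\"uchle and Lazarsfeld \cite{EKL95} did for multiplicities.

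\begin{lem}\label{lem:diff}
Let $X$ be a klt projective variety and $L'$ a $\bQ$-Cartier Weil divisor. Let $T\subset H^0(X,L')\setminus\{0\}$ be a smooth locally closed subvariety such that $(X,\frac1r\dv s)$ is not klt for any $s\in T$. Then for general $s\in T$ there is a prime divisor $E$ over $X$ such that $\ord_Es\geq rA_X(E)$ and
\[
\ord_Es'\geq(r-1)A_X(E)\qquad\text{for all }s'\in T_sT\subset H^0(X,L').
\]
\end{lem}

\begin{proof}
Let $X'\to X$ be a log resolution with reduced exceptional divisor $\Sigma$. The tautological section is a rational function $\varphi$ on $X\times T$, with effective divisor $\cD=\dv\varphi+L'\times T$. Take a log resolution $\cY$ of $(X\times T,\cD)$ with a morphism $\rho:\cY\to X'\times T$. Shrink $T$ so that this is a log resolution on every fiber and the tangent bundle of $T$ is trivial. By hypothesis there is a prime divisor $\cE\subset\cY$, smooth over $T$, with $\ord_{\cE}\cD\geq rA$, where $A=A_{X\times T}(\cE)$.

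Let $A'$ be the log discrepancy of $\cE$ with respect to $(X'\times T,\Sigma\times T)$. Since $X$ is klt, $A'\leq A$. At the generic point of $\cE$, the determinant of
\[
\rho^*\Omega^1_{X'\times T}(\log\Sigma\times T)\longrightarrow\Omega^1_{\cY}(\log\cE)
\]
vanishes to order $A'$. A vector field $\partial$ on $T$ gives a vector field on $X'\times T$ that is logarithmic along $\Sigma\times T$. If $y$ is a local equation of $\cE$, then by Cramer's rule $y^{A'}\partial$ is regular and logarithmic along $\cE$. Such a vector field does not lower $\ord_{\cE}$. Therefore
\[
\ord_{\cE}(\partial\varphi)\geq\ord_{\cE}(\varphi)-A .
\]
So $\partial\varphi$, viewed as a section of $L'\times T$, has order at least $(r-1)A$ along $\cE$. Now restrict to a general fiber and let $E$ be a component of $\cE_s$. We have $A_X(E)=A$, and the restrictions of the sections $\partial\varphi$ span $T_sT$.
\end{proof}

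\begin{prop}\label{prop:fiber}
Fix $\kappa<\kappa_n$. There is an integer $d_0$, depending only on $(n,\iota,h,\kappa)$, with the following property. Let $(X,L)\in\cS$, $d\geq d_0$ and $r=d/\iota$. Let $U\subset|dL|$ be a locally closed subvariety such that, for every $D\in U$, the pair $(X,\frac1rD)$ is not klt and $(X,D)$ is $c$-K-semistable for some $c<1$. Then $U$ has codimension at least $\kappa h(d)$ in $|dL|$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:diff} to the smooth locus $T$ of the punctured affine cone over $U$. We obtain $s$ and $E$; put $D=\dv s$. Since $\ord_ED\geq rA_X(E)$, the inequality \eqref{eq:val} gives
\[
(1-c)A_X(E)\geq A_X(E)-\tfrac cr\ord_ED\geq(1-c)S(E).
\]
Hence $A_X(E)\geq S(E)=\iota S_L(E)$. We may assume $d>\iota$. Then every element of $T_sT$ has order at least $(d-\iota)S_L(E)$ along $E$. By Proposition \ref{prop:count},
\[
\dim U+1\leq\Big(1-\big(1-\tfrac\iota d\big)^n\kappa_n\Big)\frac{Vd^n}{n!}+Cd^{n-1}.
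\]
The right side is at most $(1-\kappa)h(d)$ for all $d$ beyond a bound depending only on $(n,\iota,h,\kappa)$.
\end{proof}

\subsection{The codimension estimate}
We return to the notation of Section \ref{sec:Kmoduli}. Let $\iota$, $h$ and $d=r\iota$ be the invariants of a general pair in $Z$, as in Lemma \ref{lem:smoothable}.

\begin{thm}\label{thm:codim}
Fix $\kappa<\kappa_n$. If $r$ is large in terms of $n$ and $\kappa$, then $Z\setminus Z^{\klt}$ has codimension at least $\kappa h(d)$ in $Z$.
\end{thm}

\begin{proof}
Only finitely many $(\iota,h)$ occur, so we may assume that Proposition \ref{prop:fiber} applies. Let $p$ be the morphism from $Z$ to the Hilbert scheme that forgets $D$, and let $W$ be the closure of its image. Over a general point of $W$, every smooth member of $|dL|$ occurs in $Z$. Hence
\[
\dim Z\geq\dim W+h(d)-1 .
\]

Now fix any $X$ in the image of $p$. Every point $(X,D)$ of $Z$ lies on a curve through a general point of $Z$. By Lemma \ref{lem:smoothable}, $D\in|dL|$ for some $L$ with $(X,L)\in\cS(n,\iota,h)$. The class group of a $\bQ$-Fano variety is finitely generated, so there are only finitely many such classes $L$. Each divisor $D$ corresponds to finitely many points of the fiber of $p$. By Proposition \ref{prop:fiber}, the fibers of $p$ on $Z\setminus Z^{\klt}$ have dimension at most $(1-\kappa)h(d)-1$. Thus
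\[
\dim(Z\setminus Z^{\klt})\leq\dim W+(1-\kappa)h(d)-1\leq\dim Z-\kappa h(d).\qedhere
\]
\end{proof}

\begin{rem}
The constant $\kappa_n$ in Theorem \ref{thm:codim} is optimal. Let $r$ be an integer, and let $D\subset\bP^n$ be a general hypersurface of degree $(n+1)r$ with a point of multiplicity $nr$. Then $(\bP^n,\frac1rD)$ is lc but not klt, and $(\bP^n,D)$ is $c$-K-semistable for all $c$ by \eqref{eq:val}. These hypersurfaces have codimension $(\kappa_n+o(1))h(d)$.
\end{rem}

\section{Wall crossings and automorphic forms}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{mthm:HKL}]
By Theorem \ref{thm:codim} we can choose $r_0$ so that $Z\setminus Z^{\klt}$ has codimension at least $2$ whenever $r\geq r_0$.

(1) By \eqref{eq:CM}, the CM line bundle for the coefficient $c$ is a positive multiple of $\lambda+\beta\Delta$. Normality of $Z$ and Proposition \ref{prop:extend} give
\[
R(\sF,\lambda+\beta\Delta)=R(Z,\lambda+\beta\Delta)=R(Z_c,\lambda+\beta\Delta).
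\]
The last ring is the section ring of an ample class on $\oK_c$.

(2) The preimage of $\oK_{1-\epsilon}\setminus\sF$ is $Z_{1-\epsilon}\setminus Z^{\klt}$. The fibers of the quotient map have dimension at least $\dim G$, with equality for the general fiber. So the codimension of $\oK_{1-\epsilon}\setminus\sF$ is at least that of $Z\setminus Z^{\klt}$. In particular $R(\sF,\lambda)=R(\oK_{1-\epsilon},\lambda)$. By Lemma \ref{lem:interp} and Proposition \ref{prop:semiample}, $\lambda$ is semiample on $\oK_{1-\epsilon}$. Hence this ring is finitely generated, and we obtain a morphism $\psi:\oK_{1-\epsilon}\to\sF^*$ with connected fibers.

By \cite[Theorem 3.3]{Amb05}, a family of klt Calabi--Yau pairs over a curve whose moduli part has degree zero is generically isotrivial. The argument of Proposition \ref{prop:semiample} identifies this moduli part with $\lambda$. Hence $\lambda$ has positive degree on every complete curve in $\oK_{1-\epsilon}$ that meets $\sF$. So each point of $\sF$ is a whole fiber of $\psi$, and by Zariski's main theorem $\psi$ is an isomorphism over an open copy of $\sF$.

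It follows that $\psi$ is small. Since $\lambda+\beta\Delta$ is ample on $\oK_{1-\epsilon}$ for small $\beta>0$, the class $\Delta$ is $\psi$-ample. Therefore $\oK_{1-\epsilon}=\Proj_{\sF^*}\bigoplus_k\cO_{\sF^*}(k\Delta)$.

(3) Let $P'\subset\oK_{c'}$ be a prime divisor. It is Cartier at its generic point, so it is dominated by a $G$-invariant prime divisor $Q\subset Z_{c'}$. A general point of $Q$ lies in $Z^{\klt}$, and is $c$-K-stable by Lemma \ref{lem:interp}. Hence $Q$ maps onto a dense subset of a prime divisor $P\subset\oK_c$. The restriction of $\ord_Q$ to $\bC(Z)^G$ is a positive multiple of both $\ord_P$ and $\ord_{P'}$. Thus $P'$ is the birational transform of $P$.

Finally, $\dim\sF=h(d)-1+h^1(X,T_X)-h^0(X,T_X)$ for a general $X$. This differs from $h(d)$ by a quantity bounded in terms of $n$. So the last assertion follows from Theorem \ref{thm:codim} and the proof of (2).
\end{proof}

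\begin{proof}[Proof of Corollary \ref{mcor:GIT}]
Let $X_0$ be $\bP^n$ or $\bP^1\times\bP^1$. It is K-semistable, so $c_0=0$. It is rigid, so the locus $Z^\circ\subset Z$ where $X\cong X_0$ is open and dense. On $Z^\circ$, the class $\Delta$ is pulled back from the classifying stack of $\Aut(X_0)$, whose character group is finite. Hence a multiple of $\Delta$ has a nowhere vanishing invariant section on $Z^\circ$.

A family over a punctured curve germ in $Z^\circ$ becomes a trivial family of varieties after a finite base change. Lemma \ref{lem:min}, applied with zero boundary and the trivial filling, shows that our section is regular on $Z$. Its zero divisor represents a multiple of $\Delta$.

For $c\ll1$, K-(poly/semi)stability agrees with GIT (poly/semi)stability, by \cite[Theorem 1.4]{ADL19} and \cite[Theorem 1.4]{ADL20}. So the GIT quotient maps bijectively to the normal variety $\oK_c$, hence isomorphically. The rest is Theorem \ref{mthm:HKL}.
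\end{proof}

\section{Calabi--Yau hypersurfaces}\label{sec:CY}

In this section $r=1$ and $n\geq3$. The argument above compared the vanishing orders of members of $|-rK_X|$ with the asymptotic average $S(E)$. We cannot do this for $r=1$. Instead we replace most of $S(E)$ by the average over a basis of $H^0(X,-K_X)$, for which the comparison is immediate.

\subsection{The stability condition}
Put $q=h^0(\bP^n,-K_{\bP^n})$. We use the following theorem of Zhou.

\begin{thm}[\cite{Zho23}]\label{thm:zhou}
Consider all $(X;D_0,\dots,D_q)$, with $X$ a $\bQ$-Fano variety of fixed dimension and volume and $D_i\in|-K_X|$, such that $(X,\sum x_iD_i)$ is K-semistable for some rational $x_i\geq0$ with $\sum x_i<1$. They form a bounded family. For each of them, the closure of the set of such $(x_i)$ is a rational polytope, and only finitely many polytopes occur.
\end{thm}

Choose $\ell$ sufficiently divisible for this bounded family. Take the closure of the orbit of $\bP^n$ in the locus of the Hilbert scheme parametrizing $\bQ$-Fano varieties embedded by $|-\ell K_X|$. Let $W$ be its normalization, with universal family $f:\cX\to W$. The sheaf $\cV=f_*\cO(-K_{\cX/W})$ is locally free of rank $q$ and commutes with base change, by \cite[Chapter 3]{Kol23} and vanishing.

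Let $P\to W$ be the bundle of lines in $\cV$. It parametrizes pairs $(X,D)$, and its Hodge line bundle is $\lambda=\cO_P(1)$. For a small rational number $\eta>0$, fixed below, put
\begin{equation}\label{eq:deltaprime}
\Delta'=-\frac{1-\eta}{q}\det\cV+\eta\Delta,\qquad\Lambda_c=c\lambda+(1-c)\Delta',\qquad b=(1-c)(1-\eta).
\end{equation}

\begin{defn}
Let $P_c\subset P$ be the set of $(X,D)$ such that $(X,cD+\frac bq\sum_{i=1}^q\dv s_i)$ is K-semistable for every basis $s_1,\dots,s_q$ of $H^0(X,-K_X)$.
\end{defn}

Let $S_1(E)$ be the maximum of $\frac1q\sum\ord_Es_i$ over all bases. By \eqref{eq:val}, a pair lies in $P_c$ if and only if
\begin{equation}\label{eq:mixed}
A_X(E)\geq x\ord_ED+yS_1(E)+(1-x-y)S(E)\qquad\text{for all }E
\end{equation}
holds at $(x,y)=(c,b)$. On $\bP^n$ we have $A_X\geq S$. We also have $A_X\geq S_1$, because the Fubini--Study metric is anticanonically balanced \cite{RTZ21}. So $P_c$ contains all smooth hypersurfaces.

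For $(X,D)\in P$, consider the set of $(x,y)$ such that $(x,\frac yq,\dots,\frac yq)$ lies in the polytope of $(X;D,\dv s_1,\dots,\dv s_q)$ for every basis. By Theorem \ref{thm:zhou}, this set is one of finitely many compact rational polygons, possibly degenerate or empty. The inequality \eqref{eq:mixed} holds on it. We fix $\eta$ so small that the segment $\{(c,b)\mid0\leq c\leq1\}$ misses each of these polygons that is disjoint from the line $x+y=1$.

\begin{lem}\label{lem:lc}
The sets $P_c$ change at finitely many rational walls. All pairs in $P_{1-\epsilon}$ are lc, and every lc pair in $P_c$ lies in $P_{1-\epsilon}$. The non-lc pairs in $P_c$ are contained in a subset of $P$ of codimension at least $2$.
\end{lem}

\begin{proof}
The first claim follows from the finiteness of the polygons. The second holds because \eqref{eq:mixed} is a closed convex condition, which at $(1,0)$ says that $(X,D)$ is lc.

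Let $(X,D)\in P_c$. By the choice of $\eta$, the inequality \eqref{eq:mixed} holds at some point with $x+y=1$. Both $\ord_ED$ and $S_1(E)$ are at least $\min_{D'\in|-K_X|}\ord_ED'$. Hence $A_X(E)$ is at least this minimum for every $E$. By Bertini's theorem on a log resolution, a general member of $|-K_X|$ is lc.

So the closed locus of non-lc pairs contains no fiber of $P\to W$ that meets $P_c$. This gives codimension at least $2$ over the complement of the open orbit in $W$. Over the open orbit the same holds, because the discriminant is irreducible and its general member is nodal.
\end{proof}

\subsection{The moduli spaces}
Projective moduli spaces for stability conditions of this kind are constructed in \cite{AH26}. We give a direct construction in our case, which also identifies the polarization.

\begin{prop}\label{prop:quotient}
The ring $R(P,\Lambda_c)$ is finitely generated. The set $P_c$ is the union of the nonvanishing loci of its homogeneous elements of positive degree, and $P_c\to\oH_c:=\Proj R(P,\Lambda_c)$ is a good quotient. Moreover $R(P_c,\Lambda_c)=R(P,\Lambda_c)$.
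\end{prop}

\begin{proof}
Let $Q$ be the fiber product of $q+1$ copies of $P$ over $W$. It carries the log Fano family $(X,cD_0+\frac bq\sum_{i\geq1}D_i)$. The stack $[Q^{\sst}/G]$ is finite over the K-moduli stack of such pairs. So $Q^{\sst}$ has a projective good quotient with ample CM line bundle \cite{XZ20,LXZ22}. The determinant of the last $q$ sections is a section $\det$ of $\sum_{i\geq1}\lambda_i+\det\cV$. By \eqref{eq:CM}, the CM line bundle is a positive multiple of
\[
\widetilde\Lambda=\Lambda_c+\frac bq\Big(\sum_{i\geq1}\lambda_i+\det\cV\Big).
\]
By Proposition \ref{prop:extend}, $R(Q,\widetilde\Lambda)$ is finitely generated and does not change when $\ell$ is replaced by a multiple.

\emph{Step 1: homogeneous elements of $R(Q,\widetilde\Lambda)$ of positive degree vanish outside $Q^{\sst}$.}
Let $(X,\Theta)$ be a K-unstable fiber, with $\Theta\sim_{\bQ}-xK_X$. We claim that some test configuration with $\bQ$-Fano central fiber has negative Futaki invariant for $(X,\Theta)$. If the pair is klt, this is \cite{LX14}. Otherwise, take a rational $\tau$ slightly below the log canonical threshold of $\Theta$. Then $(X,\tau\Theta)$ is klt, and its stability threshold $\delta$ is as small as we like. By \cite{LXZ22}, $\delta$ is computed by a divisor $E$ inducing a special test configuration. We have
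\[
A_X(E)-\ord_E\Theta\leq A_X(E)-\tau\ord_E\Theta=\delta(1-\tau x)S(E)<(1-x)S(E),
\]
which proves the claim.

After increasing $\ell$, this test configuration comes from a one-parameter subgroup with a limit in $Q$. Its Hilbert--Mumford weight for $\widetilde\Lambda$ is a positive multiple of the Futaki invariant. So all invariant sections vanish at $(X,\Theta)$.

\emph{Step 2: finite generation.}
For sufficiently divisible $k$, put $u=kb/q$ and
\[
A_k=H^0\big(P,\ \cO(k\Lambda_c)\otimes\mathrm{Sym}^{uq}(\cV^\vee\otimes\bC^q)\otimes(\det\cV)^{u}\big)^G .
\]
The group $\SL(q)$ acts on the graded ring $A=\bigoplus A_k$. Let $\bT\subset\SL(q)$ be the diagonal torus. Then $A^{\bT}=R(Q,\widetilde\Lambda)$, and $\sigma\mapsto\sigma\det^u$ identifies $R(P,\Lambda_c)$ with $A^{\SL(q)}$. The Reynolds operator makes $A^{\SL(q)}$ a direct summand of the noetherian ring $A^{\bT}$ as an $A^{\SL(q)}$-module. So it is finitely generated. Also, every irreducible representation occurring in $A_k$ has a nonzero vector of weight zero, so $A_k$ is finite-dimensional.

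\emph{Step 3: the semistable locus.}
Suppose that $\sigma\in R(P,\Lambda_c)$ has positive degree and does not vanish at $(X,D)$. Then $\sigma\det^u$ does not vanish at $(X;D,\dv s_1,\dots,\dv s_q)$ for any basis. By Step 1, $(X,D)\in P_c$.

Conversely, let $(X,D)\in P_c$. Choose $k$ such that $A_k^{\bT}$ has no base point on $Q^{\sst}$. A basis of $H^0(X,-K_X)$ gives an evaluation functional in $A_k^\vee$. Each of its $\SL(q)$-translates is evaluation at another basis, and so has a nonzero component of weight zero. By the Hilbert--Mumford criterion, some homogeneous invariant polynomial of positive degree on $A_k^\vee$ is nonzero at this functional. Its image in $A^{\SL(q)}$ does not vanish at $(X,D)$.

\emph{Step 4: the quotient.}
By Step 1, the set $\{\sigma\det^u\neq0\}\subset Q$ is the preimage of an affine open subset of the good quotient of $Q^{\sst}$, so it is affine. The frame bundle of $\cV$ over $\{\sigma\neq0\}\subset P$ is a torus bundle over this set, so it is affine too. Hence its quotient $\{\sigma\neq0\}$ by $\GL(q)$ is affine. Thus $P_c\to\oH_c$ is a good quotient.

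Finally, an invariant section on $P_c$ descends to $\oH_c$, so it is integral over $R(P,\Lambda_c)$. Since $P$ is normal, it is regular on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:CY}]
The spaces $\oH_c$ are those of Proposition \ref{prop:quotient}. There are finitely many walls by Lemma \ref{lem:lc}.

(1) Put $c'=c/(1-b)\leq c/\eta$. The inequality \eqref{eq:mixed} at $(c,b)$ is a convex combination of $A_X\geq S_1$ and the inequality \eqref{eq:val} for $(X,c'D)$. So for $c\ll1$, the set $P_c$ contains all GIT semistable hypersurfaces, by \cite[Theorem 1.4]{ADL19}.

Over the open orbit of $W$ the class $\Delta'$ is trivial. Hence restriction embeds $R(P,\Lambda_c)$ in a Veronese subring $I$ of the ring of invariants of forms of degree $n+1$. Its elements of positive degree have no common zero on the GIT semistable locus, so $I$ is integral over it. Elements of $I$ are rational sections on the normal variety $P$, so they are regular. Thus $R(P,\Lambda_c)=I$.

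(2) The classes $\lambda$ and $\Delta'$ descend to $\oH_{1-\epsilon}$, since $\Lambda_c$ does for all $c$ in the last chamber. Lemma \ref{lem:lc} and Proposition \ref{prop:semiample} show that the pairs are lc and that $\lambda$ is semiample. We identify the ample model below.

(3) By Lemma \ref{lem:lc}, $P_c\setminus P_{1-\epsilon}$ has codimension at least $2$. Hence
\[
R(P,\Lambda_c)\subset R(P_{1-\epsilon},\Lambda_c)\subset R(P_{1-\epsilon}\cap P_c,\Lambda_c)=R(P_c,\Lambda_c)=R(P,\Lambda_c).
\]
So all these rings agree, and $\oH_c$ is the ample model of $\lambda+\beta\Delta'$ on $\oH_{1-\epsilon}$. The dimension of $\oH_{1-\epsilon}$ is at most that of the GIT quotient. So by (1) this class is big for $\beta\gg0$. Since $\lambda$ is semiample, it is big for all $\beta>0$. The map to the ample model of a big divisor is a birational contraction.

In particular, $\oH_{1-\epsilon}$ is birational to the moduli space of smooth hypersurfaces. There $\lambda$ is the Hodge bundle $H^0(D,K_D)$ by adjunction. The proof of Proposition \ref{prop:semiample} identifies $\lambda$ on $\oH_{1-\epsilon}$ with the moduli b-divisor, that is, with the Schmid extension of this bundle. So $R(\oH_{1-\epsilon},\lambda)$ is the ring of sections of moderate growth, whose $\Proj$ is the Baily--Borel compactification of \cite[Theorem 1.7]{BFMT25}.
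\end{proof}

\begin{thebibliography}{ADLLZ26}

\bibitem[AH26]{AH26} H.~Abban and M.~Hattori, \emph{K-moduli for linear systems on Fano varieties}, arXiv:2612.22329.

\bibitem[Amb05]{Amb05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005).

\bibitem[ADL19]{ADL19} K.~Ascher, K.~DeVleming and Y.~Liu, \emph{Wall crossing for K-moduli spaces of plane curves}, arXiv:1909.04576.

\bibitem[ADL20]{ADL20} K.~Ascher, K.~DeVleming and Y.~Liu, \emph{K-moduli of curves on a quadric surface and K3 surfaces}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem[ADL21]{ADL21} K.~Ascher, K.~DeVleming and Y.~Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. \textbf{232} (2023).

\bibitem[ADLLZ26]{ADLLZ26} K.~Ascher, K.~DeVleming, H.~Luo, Y.~Liu and J.~Zhao, \emph{Birational geometry of K-moduli spaces of genus four curves}, arXiv:2611.10415.

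\bibitem[BFMT25]{BFMT25} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BX19]{BX19} H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[CP21]{CP21} G.~Codogni and Zs.~Patakfalvi, \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. \textbf{223} (2021).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

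\bibitem[Fuj19]{Fuj19} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\bQ$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

\bibitem[Gr\"u60]{Gru60} B.~Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960).

\bibitem[HL20]{HL20} J.~Han and J.~Liu, \emph{Effective birationality for sub-pairs with real coefficients}, arXiv:2007.01849.

\bibitem[Hat22]{Hat22} M.~Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, arXiv:2211.03108.

\bibitem[HM26]{HM26} M.~Hattori and Y.~Maeda, \emph{K-moduli wall crossing and automorphic forms for the moduli space of rational elliptic surfaces}, arXiv:2610.10777.

\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992).

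\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LO16]{LO16} R.~Laza and K.~O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, arXiv:1607.01324.

\bibitem[LO21]{LO21} R.~Laza and K.~O'Grady, \emph{GIT versus Baily--Borel compactification for K3's which are double covers of $\bP^1\times\bP^1$}, Adv. Math. \textbf{383} (2021).

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Li17]{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017).

\bibitem[LX14]{LX14} C.~Li and C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).

\bibitem[LXZ22]{LXZ22} Y.~Liu, C.~Xu and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

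\bibitem[Loo03]{Loo03} E.~Looijenga, \emph{Compactifications defined by arrangements, II: locally symmetric varieties of type IV}, Duke Math. J. \textbf{119} (2003).

\bibitem[RTZ21]{RTZ21} Y.~Rubinstein, G.~Tian and K.~Zhang, \emph{Basis divisors and balanced metrics}, J. Reine Angew. Math. \textbf{778} (2021).

\bibitem[XZ20]{XZ20} C.~Xu and Z.~Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. \textbf{192} (2020).

\bibitem[Zho23]{Zho23} C.~Zhou, \emph{On the shape of K-semistable domain and wall crossing for K-stability}, arXiv:2302.13503.

\end{thebibliography}
\end{document}
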